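\documentclass[reqno,10pt,centertags]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\bbN}{{\mathbb{N}}}
\newcommand{\bbZ}{{\mathbb{Z}}}
\newcommand{\bbR}{{\mathbb{R}}}
\newcommand{\bbC}{{\mathbb{C}}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\sH}{{\mathfrak H}}
\newcommand{\ol}{\overline}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\pol}{pol}
\DeclareMathOperator{\diam}{diam}

\allowdisplaybreaks \numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
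\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Lower Bounds for the Spectral Shift Function]{Dirichlet decoupling, lower bounds for the spectral shift function, and P\'olya's theorem with optimal remainder}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove lower bounds for the spectral shift function (the scattering phase) of an arbitrary compact obstacle $K\subset\bbR^n$, $n\geq2$. They hold at every energy, and their constants depend only on $n$. The spectral shift function is at least a fixed multiple of its Weyl term, and more generally of the sum of the polarizabilities of the wavelength-size pieces of $K$. For $n\geq3$ it is comparable to the Bessel capacity of $K$ at the scale of the wavelength, up to a logarithmic factor. As an application we improve P\'olya's theorem on tiling domains by a second term of optimal order, with a constant that does not depend on the tile.
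\end{abstract}

\maketitle

{\scriptsize \tableofcontents}

\section{Introduction} \label{s1}

This paper is concerned with the following question: {\it How many states below one given energy does the Laplacian on $\bbR^n$ lose when a Dirichlet condition is imposed on a compact set $K$?}

Let $A=-\Delta$ in $L^2(\bbR^n)$, and let $A_K$ be the Dirichlet Laplacian in $\bbR^n\backslash K$, with its resolvent extended by zero to $L^2(\bbR^n)$. The loss is measured by Krein's spectral shift function $\xi(\,\cdot\,;K)$, which is determined by
\begin{equation}\label{1.1}
\tr\big((A+E)^{-p}-(A_K+E)^{-p}\big)
=p\int_0^\infty\frac{\xi(\lambda;K)\,d\lambda}{(\lambda+E)^{p+1}},\quad E>0,
\end{equation}
for integers $p>n/2$ (see \cite[Ch.~8]{Ya92} for background). For a smooth obstacle with connected exterior, $\xi$ is the scattering phase. If $K=\cC$ is the common boundary of an interior domain $\Omega_+$ and its exterior $\Omega_-$, then $A_K=(-\Delta_{D,\Omega_+})\oplus(-\Delta_{D,\Omega_-})$. In this case $A$ and $A_K$ are the coupled and the decoupled operator which motivate the work of Behrndt, Derkach, Gesztesy, and Mitrea \cite{BDGM18}.

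Several partial answers are known. First, $\xi\geq0$, since $A_K\geq A$. Second, with $v_n$ the volume of the unit ball and
\begin{equation}
W(\lambda;K):=(2\pi)^{-n}v_n|K|\lambda^{n/2},
\end{equation}
a fixed smooth obstacle satisfies the Weyl law
\begin{equation}\label{1.3}
\xi(\lambda;K)=(1+o(1))W(\lambda;K),\quad\lambda\to\infty.
\end{equation}
We refer to \cite{JK78} for star-shaped obstacles and to \cite{Ch98}, \cite{Me88}, \cite{Ro96} for the general case. Third, for perturbations by potentials there are upper bounds, both pointwise and in the mean (see, e.g., \cite{HKNSV06}, \cite{Pu98}, \cite{So93}), and the Lieb--Thirring inequalities at positive density in \cite{FLLS13} bound the primitive of $\xi$ from below.

None of these results gives a positive lower bound for $\xi$ at a prescribed energy that is uniform in the shape of $K$, and we are not aware of such a bound in the literature. In dimension one there is none. For $K=\{0,\pi,\dots,N\pi\}\subset\bbR$ one computes
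\begin{equation}\label{1.4}
\xi(k^2;K)=\tfrac12+N(k-\lfloor k\rfloor)\,\text{ for a.e.\ }k>0,
\end{equation}
so that just above $k=1$ arbitrarily many points have the effect of a single one. They sit at the nodes of a standing wave. One has to rule out that a complicated set in $\bbR^n$, with cavities tuned to the given energy, hides in a similar way.

The question is tied to P\'olya's conjecture. Let $N(\lambda;\Omega)$ be the number of Dirichlet eigenvalues $\lambda_j(\Omega)\leq\lambda$ of a bounded open set $\Omega$. The conjecture asserts that $N(\lambda;\Omega)\leq W(\lambda;\Omega)$. P\'olya \cite{Po61} proved this for domains which tile space. It is known for balls \cite{FLPS23}, and Tang and Wang \cite{TW26} recently proved it, in strict form, for simply connected planar domains (see also \cite{Ba26}). P\'olya's theorem follows from $\xi\geq0$, applied to the walls of a tiling. The inequality $\xi\geq W$ for all compact $K$ would imply the full conjecture (Remark~\ref{r5.4}).

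We can now describe our results. Throughout, $n\geq2$, $K\subset\bbR^n$ is an arbitrary compact set, $k>0$ is arbitrary, and the positive constants depend only on $n$. The principal estimate is
\begin{equation}\label{1.5}
\xi(k^2;K)\geq c\,k^n\sum_Q\pol(K\cap Q)\geq c\,k^n|K|
\end{equation}
(Theorem~\ref{t4.5}). Here $Q$ runs through a grid of cubes of side $\eps_n/k$, and
\begin{equation}\label{1.6}
\pol(F):=\max_{1\leq i\leq n}\inf\big\{\|\nabla w\|_{L^2}^2\,\big|\,w\in C_0^\infty(\bbR^n),\ w-x_i\text{ is constant near }F\big\}
\end{equation}
is a version of the polarizability of the conductor $F$ (cf.\ \cite{PS51}). Thus $\xi\geq W$ does hold up to a dimensional factor. Moreover, \eqref{1.5} detects sets of measure zero, such as interfaces. Next, let
\begin{equation}\label{1.7}
\capa(F):=\inf\big\{\|w\|_{H^1}^2\,\big|\,w\in C_0^\infty(\bbR^n),\ w=1\text{ near }F\big\}
\end{equation}
be the Bessel capacity. For $n\geq3$ we show that
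\begin{equation}\label{1.8}
\frac{c\,\capa(kK)}{\ln^2(8+\capa(kK))}\leq\xi(k^2;K)\leq C\capa(kK)
\end{equation}
(Theorem~\ref{t4.6}), the main point being the lower bound. In Section~\ref{s5} we deduce that $\xi(k^2;K)$ is comparable to $k^s\cH^s(K)$ for Ahlfors regular sets of dimension $s>n-2$, whenever $k\diam(K)\geq1$. We also deduce that every bounded open set $\Omega$ which tiles $\bbR^n$ satisfies
\begin{equation}\label{1.9}
\lambda_j(\Omega)\geq4\pi^2\bigg(\frac{j+c\,j^{1-1/n}}{v_n|\Omega|}\bigg)^{2/n},\quad j\in\bbN
\end{equation}
(Theorem~\ref{t5.3}). P\'olya's theorem is the case $c=0$. The cube shows that the exponent $1-1/n$ cannot be increased. Lower order corrections were known for sums of eigenvalues, starting with \cite{Me03}, and quantitative forms of P\'olya's inequality for special classes of domains are studied in \cite{JL25}.

Two things are left open. Our constant in \eqref{1.5} is not the Weyl constant, so we do not prove P\'olya's conjecture for any new domain. We also do not know whether the logarithm in \eqref{1.8} is needed.

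The proofs insert the pieces of $K$ one at a time, in the order of their height. Up to errors of small rank, the pieces already in place act on the next one only through a reflection operator, which is a contraction. A reflected wave can cancel the incident wave at a point, or cancel its vertical derivative there, but it cannot do both. This gives \eqref{1.5}. For \eqref{1.8} we show that the reflection operator must vary a great deal in order to produce many nodes, and that its variation is bounded by the spectral shift already gained. The recursion for the reflection operator is the classical one from the theory of layered media (cf.\ \cite{Re62}). The idea of accumulating phase while a set is grown was suggested by the work of Tang and Wang \cite{TW26}, as presented in \cite{Ba26}. We do not use their results.

Section~\ref{s2} expresses $\xi$ through the single layer operator of $K$. Section~\ref{s3} treats the abstract model of pieces coupled in order. Section~\ref{s4} reduces the single layer operator to this model and proves \eqref{1.5} and \eqref{1.8}, and Section~\ref{s5} contains the applications.

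We close with some notation. Scalar products are linear in the second entry. The trace norm and the Hilbert--Schmidt norm are $\|\cdot\|_1$ and $\|\cdot\|_2$, and $n_-(X)$ is the number of negative eigenvalues of a Hermitian matrix $X$. We write $H^{\pm1}=H^{\pm1}(\bbR^n)$, with $\|w\|_{H^1}^2=\|\nabla w\|^2_{L^2}+\|w\|^2_{L^2}$, and $H^{-1}_K$ for the elements of $H^{-1}$ supported in $K$. For these, $\widehat\tau(\zeta)=\langle\tau,e^{-i\zeta\cdot x}\rangle$. Lebesgue and Hausdorff measure are denoted by $|\cdot|$ and $\cH^s$. Unless stated otherwise, $c$ and $C$ are positive constants which depend only on $n$ and may change from line to line.

\section{Single Layer Operators and the Spectral Shift Function} \label{s2}

In this section we derive the representation of $\xi$ on which everything else rests. Formulas of this type are due to Pushnitski \cite{Pu98}. For their relation to Weyl functions and Dirichlet-to-Neumann maps see \cite{BGN18}. As $K$ is arbitrary, we include a proof.

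A sesquilinear form (or matrix) $M=X+iY$ on a finite-dimensional space, with $X,Y$ Hermitian, is called {\it dissipative} if $Y\geq0$.

\begin{definition}
The {\em phase} of a dissipative form $M=X+iY$ is
\begin{equation}\label{2.1}
\Phi(M):=\frac1\pi\int_\bbR n_-(X+\sigma Y)\,\frac{d\sigma}{1+\sigma^2}.
\end{equation}
\end{definition}

\begin{lemma}\label{l2.2}
The following assertions $(i)$--$(iv)$ hold: \\[1mm]
$(i)$ $\Phi$ is nonincreasing in $X$. It is unchanged under multiplication by a positive number and under pull-back by a linear surjection. Restriction to a subspace of codimension $d$ lowers it by an amount between $0$ and $d$. \\[1mm]
$(ii)$ $\Phi$ is lower semicontinuous. \\[1mm]
$(iii)$ If $M$ is invertible, then $\pi\Phi(M)$ is the sum of the arguments, taken in $[0,\pi]$, of the eigenvalues of $M$. \\[1mm]
$(iv)$ If $M$ and its leading block $M'$ are invertible, then the Schur complement $S$ of $M'$ is dissipative, and $\Phi(M)=\Phi(M')+\Phi(S)$.
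\end{lemma}

\begin{proof}
Items $(i)$ and $(ii)$ follow from the same properties of $n_-$ and Fatou's lemma.

The sum in $(iii)$ is a continuous branch of $\arg\det(M)$ on the invertible dissipative matrices. Since the general linear group is connected, it is invariant under congruence. If $Y>0$, then $M$ is congruent to a diagonal matrix, for which $(iii)$ is immediate. In general one replaces $Y$ by $Y+\delta I$ and lets $\delta\downarrow0$. The integrand in \eqref{2.1} converges a.e., because the polynomial $\det(X+\sigma Y)$ does not vanish at $\sigma=i$.

In $(iv)$, the form $S$ is a pull-back of $M$, so it is dissipative. As $\det(M)=\det(M')\det(S)$, the two sides differ by an even integer which depends continuously on $M$. It vanishes at $M=iI$, hence on the convex set $\{Y>0\}$, and hence in general.
\end{proof}

For $z\in\bbC\backslash[0,\infty)$ the {\it single layer form} on $H^{-1}_K$ is
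\begin{equation}\label{2.2}
\cS_z[\tau,\tau']:=(2\pi)^{-n}\int_{\bbR^n}\frac{\ol{\widehat\tau(\zeta)}\,\widehat{\tau'}(\zeta)}{|\zeta|^2-z}\,d^n\zeta .
\end{equation}
Since $K$ is compact, the limit $\cS_\lambda:=\cS_{\lambda+i0}$ exists for every $\lambda>0$, and it is a bounded dissipative form on $H^{-1}_K$.

\begin{theorem}\label{t2.3}
The function
\begin{equation}\label{2.3}
\xi(\lambda;K):=\sup\big\{\Phi(\cS_\lambda\upharpoonright\cY)\,\big|\,\cY\subseteq H^{-1}_K,\ \dim(\cY)<\infty\big\},\quad\lambda>0,
\end{equation}
satisfies \eqref{1.1} for all $E>0$ and all integers $p>n/2$.
\end{theorem}

\begin{proof}
Choose finite-dimensional spaces $\cY_1\subseteq\cY_2\subseteq\cdots$ whose union is dense in $H^{-1}_K$, and let $G_N(z)$ be the matrix of $\cS_z\upharpoonright\cY_N$ in some basis. By Lemma~\ref{l2.2}\,$(i)$,\,$(ii)$, $\Phi(G_N(\lambda))$ increases to \eqref{2.3}.

Let $R=(A+E)^{-1}$, and let $P_N$ and $P$ be the orthogonal projections in $L^2(\bbR^n)$ onto $R^{1/2}\cY_N$ and $R^{1/2}H^{-1}_K$. Then $R_N:=R^{1/2}(I-P_N)R^{1/2}$ is the solution operator of the variational problem for $-\Delta+E$ on the subspace of $H^1$ annihilated by all $\ol\tau$, $\tau\in\cY_N$. In particular, it satisfies the resolvent identity in $E$. In the same way, $R^{1/2}(I-P)R^{1/2}=(A_K+E)^{-1}$.

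The function $\ln\det(G_N(z))$ is real for $z<0$. In the upper half-plane it has the bounded imaginary part $\pi\Phi(G_N(z))$. Its boundary values are therefore finite a.e., and its Herglotz representation gives
\[
\tr(R-R_N)=\tr\big(G_N(-E)^{-1}G_N'(-E)\big)=\int_0^\infty\frac{\Phi(G_N(\lambda))\,d\lambda}{(\lambda+E)^2}.
\]
Differentiating in $E$, one obtains \eqref{1.1} with $R_N^p$ on the left and $\Phi(G_N(\lambda))$ on the right.

It remains to let $N\to\infty$ on the left. For $a>0$ and $\chi\in C_0^\infty(\bbR^n)$ equal to $1$ near $K$ one has $R^aP=R^{a+1/2}\chi R^{-1/2}P$. Multiplication by $\chi$ from $H^{2a+1}(\bbR^n)$ to $H^1$ has singular values $O(j^{-2a/n})$. Hence, for $a\leq p$, $R^aP$ belongs to the Schatten class of order $p/a$, and $R^aP_N\to R^aP$ in that class. Now $R^p-R_N^p$ is a signed sum of products $R^{a_0}P_NR^{a_1}\cdots P_NR^{a_l}$ with $l\geq1$, $a_i>0$, and $\sum_ia_i=p$. By H\"older's inequality each of them converges in trace norm.
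\end{proof}

Formula \eqref{1.1} determines $\xi$ almost everywhere. From now on we use the representative \eqref{2.3}, which is defined at every $\lambda>0$. It is nondecreasing in $K$, it is invariant under isometries, and
\begin{equation}\label{2.4}
\xi(k^2;K)=\xi(1;kK).
\end{equation}

\section{The Ordered Coupling Model} \label{s3}

In this section we study the model for pieces which communicate only through waves traveling up or down.

\begin{hypothesis}\label{h3.1}
Let $\cX_1,\dots,\cX_N$ be finite-dimensional Hilbert spaces, let $\sH_\pm$ be Hilbert spaces, and let $F_{\pm,j}:\cX_j\to\sH_\pm$ be linear maps.
\end{hypothesis}

We introduce the block matrix $T$ on $\cX=\cX_1\oplus\dots\oplus\cX_N$ by
\begin{equation}\label{3.1}
T_{jl}:=\begin{cases}iF_{+,j}^*F_{+,l},&j>l,\\
\frac i2\big(F_{+,j}^*F_{+,j}+F_{-,j}^*F_{-,j}\big),&j=l,\\
iF_{-,j}^*F_{-,l},&j<l,\end{cases}
\end{equation}
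and the numbers
\begin{equation}\label{3.2}
a_j:=\tfrac12\big(\|F_{+,j}\|_2^2+\|F_{-,j}\|_2^2\big),\quad
g_j:=a_j-\|F_{-,j}F_{+,j}^*\|_1 .
\end{equation}
Let $T^{(j)}$ be the compression of $T$ to $\cX_1\oplus\dots\oplus\cX_j$, and let $F_\pm^{(j)}$ be the row operator $(F_{\pm,1},\dots,F_{\pm,j})$. Then
\begin{equation}\label{3.3}
\Im\big(z,T^{(j)}z\big)=\tfrac12\big(\|F_+^{(j)}z\|^2+\|F_-^{(j)}z\|^2\big),
\end{equation}
so $T^{(j)}$ is dissipative. We call $\beta>0$ {\it admissible} if $I+\beta T^{(j)}$ is invertible for all $j$. This excludes only finitely many values. For admissible $\beta$ we define the {\it reflection operators} $r_j:\sH_-\to\sH_+$ by
\begin{equation}\label{3.4}
r_0:=0,\quad r_j:=\beta F_+^{(j)}\big(I+\beta T^{(j)}\big)^{-1}\big(F_-^{(j)}\big)^*.
\end{equation}

\begin{theorem}\label{t3.2}
Assume Hypothesis~\ref{h3.1}. Then the following assertions $(i)$--$(iv)$ hold: \\[1mm]
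$(i)$ If $\beta$ is admissible, then $\|r_j\|\leq1$ for all $j$. \\[1mm]
$(ii)$ $\Phi(I+\beta T)\leq2\beta\sum_ja_j$ for every $\beta>0$. \\[1mm]
$(iii)$ If $4\beta a_j\leq1$ for all $j$, then $\beta$ is admissible and
\begin{equation}\label{3.5}
\Phi(I+\beta T)\geq\frac\beta5\sum_{j=1}^N\Big(a_j+\Im\tr\big(F_{+,j}^*r_{j-1}F_{-,j}\big)\Big).
\end{equation}
The $j$th term of this sum is at least $g_j$, and $g_j\geq0$. \\[1mm]
$(iv)$ If $\beta$ is admissible and $\dim(\cX_j)=1$ for all $j$, then
\begin{equation}\label{3.6}
\sum_{j=1}^N\|r_j-r_{j-1}\|_1\leq2\pi\,\Phi(I+\beta T).
\end{equation}
\end{theorem}

\begin{proof}
$(i)$ Let $y\in\sH_-$ and $(I+\beta T^{(j)})z=(F_-^{(j)})^*y$. By \eqref{3.3},
\[
\frac\beta2\big(\|F_+^{(j)}z\|^2+\|F_-^{(j)}z\|^2\big)=\Im\big(F_-^{(j)}z,y\big)
\leq\frac\beta2\|F_-^{(j)}z\|^2+\frac1{2\beta}\|y\|^2,
\]
and hence $\|r_jy\|=\beta\|F_+^{(j)}z\|\leq\|y\|$. \\[2mm]
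$(ii)$ By Lemma~\ref{l2.2}\,$(ii)$ we may assume that $\beta$ is admissible. The Schur complement of $I+\beta T^{(j-1)}$ in $I+\beta T^{(j)}$ is
\begin{equation}\label{3.7}
S_j=I+\beta T_{jj}+\beta F_{+,j}^*r_{j-1}F_{-,j}.
\end{equation}
By $(i)$ and Lemma~\ref{l2.2}\,$(iv)$,
\begin{equation}\label{3.8}
\|S_j-I\|_1\leq2\beta a_j,\quad\Phi(I+\beta T)=\sum_j\Phi(S_j).
\end{equation}
For $\mu\neq0$ in the closed upper half-plane one has $\arg(\mu)\leq\pi|\mu-1|$. The sum of the moduli of the eigenvalues of a matrix is at most its trace norm, so $\Phi(S_j)\leq\|S_j-I\|_1$. \\[2mm]
$(iii)$ Induction on $j$, using the proof of $(i)$, gives $\|S_j-I\|_1\leq1/2$ and the invertibility of $I+\beta T^{(j)}$. The eigenvalues $\mu$ of $S_j$ satisfy $\Im(\mu)\geq0$ and $|\mu|\leq3/2$, so $\arg(\mu)\geq\frac23\Im(\mu)$. Thus $\Phi(S_j)\geq\frac15\Im\tr(S_j)$, which yields \eqref{3.5}. Finally,
\[
\big|\tr\big(F_{+,j}^*r_{j-1}F_{-,j}\big)\big|\leq\|F_{-,j}F_{+,j}^*\|_1\leq a_j .
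\]
$(iv)$ We identify $F_{\pm,j}$ with vectors $f_\pm$ and write $r=r_{j-1}$. Block inversion in \eqref{3.4} gives
\[
(r_j-r)y=\beta S_j^{-1}\,(f_-+ir^*f_+,y)\,(f_+-irf_-),\quad y\in\sH_-.
\]
As $r$ is a contraction, the squared norms of $f_+-irf_-$ and of $f_-+ir^*f_+$ are both at most $2a_j+2\Im(f_+,rf_-)=2\beta^{-1}\Im(S_j)$. Hence $\|r_j-r\|_1\leq2\sin(\arg(S_j))\leq2\pi\Phi(S_j)$, and \eqref{3.8} completes the proof.
\end{proof}

Item $(iv)$ will be combined with the next lemma. Its proof is the classical dyadic argument of Rademacher and Menshov.

\begin{lemma}\label{l3.3}
Let $r_0=0,r_1,\dots,r_N$ be contractions with $\sum_j\|r_j-r_{j-1}\|_1\leq V$. Let $Z_1,\dots,Z_N$ be linear functionals such that $\sum_j|Z_j(r)|^2\leq C_0\|r\|_2^2$ for all Hilbert--Schmidt operators $r$. Then the number $D$ of indices $j$ with $|Z_j(r_{j-1})|\geq1$ is zero or satisfies
\begin{equation}
D\leq2C_0V(1+\log_2D)^2.
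\end{equation}
\end{lemma}

\begin{proof}
Let $j_1<\dots<j_D$ be these indices. Put $s_0=0$ and $s_i=r_{j_i-1}$. For a dyadic interval $I=(a,b]\subseteq(0,D]$ of integer length, let $\Delta_I=s_b-s_a$. Such intervals have $L=1+\lfloor\log_2D\rfloor$ different lengths, and each $s_i$ is a sum of at most $L$ of the operators $\Delta_I$. Hence $1\leq L\sum_I|Z_{j_i}(\Delta_I)|^2$. Summing over $i$ and using $\|\Delta_I\|\leq2$, one gets
\[
D\leq LC_0\sum_I\|\Delta_I\|_2^2\leq2LC_0\sum_I\|\Delta_I\|_1\leq2C_0L^2V. \qedhere
\]
\end{proof}

\section{Bounds at a Fixed Energy} \label{s4}

This section contains the proofs of \eqref{1.5} and \eqref{1.8}. By \eqref{2.4} it suffices to work at the energy $\lambda=1$. We first construct a monopole and a dipole on each small piece of $K$.

\begin{lemma}\label{l4.1}
Let $F$ be a compact subset of a cube with center $x^0$ and sufficiently small side $\eps$. Then the following assertions hold, with $C$ independent of $\eps$: \\[1mm]
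$(i)$ For $m=\capa(F)$ there is $\tau\in H^{-1}_F$ with $\|\tau\|_{H^{-1}}\leq1$ and
\begin{equation}\label{4.1}
\big|e^{i\zeta\cdot x^0}\widehat\tau(\zeta)-m^{1/2}\big|\leq C(\eps m)^{1/2}|\zeta|,\quad\zeta\in\bbR^n.
\end{equation}
$(ii)$ There are a number $m$ with $\pol(F)\leq m\leq\capa(F)$, a point $\bar x\in\bbR^n$, a vector $\nu\in[-1,1]^n$ with some coordinate equal to $1$, and a contraction $J:\bbC^2\to H^{-1}_F$, such that
\begin{equation}\label{4.2}
\big|e^{i\zeta\cdot\bar x}\widehat{Jz}(\zeta)-m^{1/2}\big(z_1-i(\nu\cdot\zeta)z_2\big)\big|\leq C(\eps m)^{1/2}|\zeta|^2|z|,\quad\zeta\in\bbR^n,\ z\in\bbC^2.
\end{equation}
\end{lemma}

\begin{proof}
For smooth $f$ choose $w\in C_0^\infty(\bbR^n)$ equal to $f$ near $F$, and let $[f]$ be the projection of $w$ in $H^1$ onto the orthogonal complement of $C_0^\infty(\bbR^n\backslash F)$. Then $[f]$ does not depend on $w$, and $\|[f]\|$ is the infimum of $\|w\|_{H^1}$ over all such $w$. If $h$ is a real element of this orthogonal complement, then $\tau_h:=(I-\Delta)h$ lies in $H^{-1}_F$, it has the same norm as $h$, and $\langle\tau_h,f\rangle=(h,[f])$.

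We claim that for smooth $f$ and $g$,
\begin{equation}\label{4.3}
\big\|[(g-g(x^0))f]\big\|\leq C\eps^{1/2}\|\nabla g\|_{L^\infty}\|[f]\|.
\end{equation}
Indeed, take a cutoff $\chi$ which equals $1$ near the cube, is supported in the doubled cube $Q'$, and satisfies $|\nabla\chi|\leq C/\eps$. Then $\chi(g-g(x^0))$ is bounded by $C\eps\|\nabla g\|_{L^\infty}$, and its gradient is bounded by $C\|\nabla g\|_{L^\infty}$. Moreover, $\|w\|_{L^2(Q')}^2\leq C\eps\|w\|^2_{H^1}$ by the trace inequality on hyperplanes. This proves \eqref{4.3}.

If $\capa(F)=\|[1]\|^2$ vanishes, then so does $\pol(F)$, and both assertions are trivial. Otherwise $(i)$ follows from \eqref{4.3}, with $\tau=\tau_h$ and $h=[1]/\|[1]\|$.

For $(ii)$, choose $\bar x$ so that the elements $d_i:=[x_i-\bar x_i]$ are orthogonal to $[1]$. By \eqref{4.3}, $|\bar x-x^0|\leq C\eps^{1/2}$ and $\|d_i\|\leq C\eps^{1/2}\|[1]\|$. Let $m=\max_i\|d_i\|^2=\|d_l\|^2$. Then $\pol(F)\leq m\leq\capa(F)$ for small $\eps$, and we may assume $m>0$. Set
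\[
h_1=\frac{m^{1/2}[1]}{\|[1]\|^2},\quad h_2=\frac{d_l}{m^{1/2}},\quad
Jz=z_1\tau_{h_1}+z_2\tau_{h_2},\quad\nu_i=\frac{(d_l,d_i)}m .
\]
As $h_1$ and $h_2$ are orthogonal and of norm at most one, $J$ is a contraction. Now write
\[
e^{-i\zeta\cdot(x-\bar x)}=1-i\,\zeta\cdot(x-\bar x)\,g(x),\quad g(x)=\int_0^1e^{-i\sigma\zeta\cdot(x-\bar x)}\,d\sigma.
\]
Here $|\nabla g|\leq|\zeta|$ and $|g(x^0)-1|\leq C\eps^{1/2}|\zeta|$. By \eqref{4.3}, the element $[e^{-i\zeta\cdot(x-\bar x)}]$ differs from $[1]-i\sum_{j}\zeta_jd_j$ by at most $C(\eps m)^{1/2}|\zeta|^2$ in norm. Taking scalar products with $h_1$ and $h_2$ yields \eqref{4.2}.
\end{proof}

Next we compare the single layer form with the model of Section~\ref{s3}. We write $x=(t,y)$ and $\zeta=(s,\eta)$, with $t,s\in\bbR$.

\begin{hypothesis}\label{h4.2}
Let $0<\eps<n^{-1/2}$, and let $x^1,\dots,x^N$ be distinct points of a translate of $\eps\bbZ^n$, numbered so that their first coordinates are nondecreasing. Let $\cX_j$ be finite-dimensional Hilbert spaces, and let $J_j:\cX_j\to H^{-1}$ be contractions whose values are supported in $\ol{B(x^j,1/2)}$. Suppose that, for some numbers $0\leq m_j\leq C_0$,
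\begin{equation}\label{4.4}
\big|\widehat{J_jz}(\zeta)\big|\leq C_0\,m_j^{1/2}(1+|\zeta|)^2\|z\|,\quad z\in\cX_j,\ \zeta\in\bbR^n.
\end{equation}
\end{hypothesis}

Put $m=\sum_jm_j$, and $Jz=\sum_jJ_jz_j$ for $z\in\cX=\bigoplus_j\cX_j$. Since the supports have bounded overlap, $\|J\|\leq C$. Here, and in the next two statements, the constants may depend on $\eps$ and $C_0$. In all applications these two numbers depend only on $n$.

Let $\Sigma_\pm=\{\omega\in S^{n-1}\,|\,\pm\omega_1>0\}$, equipped with $\frac12(2\pi)^{1-n}$ times surface measure, and let $\alpha$ be the total mass of either hemisphere. We define $T$ by \eqref{3.1}, with
\begin{equation}\label{4.5}
\sH_\pm=L^2(\Sigma_\pm),\quad F_{\pm,j}z=\widehat{J_jz}\upharpoonright\Sigma_\pm .
\end{equation}
By \eqref{4.4}, $a_j\leq Cm_j$. For a function $f$ with $0\leq f\leq f_1+C(1+|\zeta|^2)^{-1}$, $f_1\in L^1(\bbR^n)$ compactly supported, let $B_f\geq0$ be the operator in $\cX$ with quadratic form $(2\pi)^{-n}\int f|\widehat{Jz}|^2\,d^n\zeta$. Again by \eqref{4.4},
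\begin{equation}\label{4.6}
\tr(B_f)\leq Cm\|f\|_{L^1}\,\text{ if $f$ is supported in }|\zeta|\leq4.
\end{equation}
Finally, fix an even function $\theta\in C_0^\infty(-3,3)$ with $0\leq\theta\leq1$ and $\theta=1$ on $[-2,2]$, and put
\begin{equation}
b(\zeta):=\frac{1-\theta(s)\mathbf 1_{\{|\eta|<1\}}}{|\zeta|^2-1}\geq0.
\end{equation}
This function is singular only at the equator $s=0$, $|\eta|=1$. For $M\geq1$, let $b_M$ be $b$ times the indicator function of $\{|\zeta|^2<1+1/M\}$. Then
\begin{equation}\label{4.8}
b\leq b_M+\frac{3M}{1+|\zeta|^2},\quad
\|b_M\|_{L^1}\leq C\int_\bbR\int_0^{1/M}\frac{du\,ds}{s^2+u}\leq CM^{-1/2}.
\end{equation}

\begin{lemma}\label{l4.3}
Assume Hypothesis~\ref{h4.2}. Then there is a self-adjoint operator $E$ in $\cX$ with $\|E\|_2^2\leq Cm$ such that
\begin{equation}
\cS_1[Jz,Jz']=\big(z,(T+B_b+E)z'\big),\quad z,z'\in\cX.
\end{equation}
\end{lemma}

\begin{proof}
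Let $\kappa=(1-|\eta|^2)^{1/2}$. After $b$ is subtracted from the multiplier $(|\zeta|^2-1-i0)^{-1}$, what remains is convolution with the even kernel
\[
G(t,y)=(2\pi)^{1-n}\int_{|\eta|<1}e^{i\eta\cdot y}\Big(\check\theta*\frac{i\,e^{i\kappa|\cdot|}}{2\kappa}\Big)(t)\,d^{n-1}\eta,
\]
where $\check\theta$ is the inverse Fourier transform of $\theta$. The block $iF_{\pm,j}^*F_{\pm,l}$ corresponds to convolution with $U(\pm x)$, where
\[
U(t,y)=(2\pi)^{1-n}\int_{|\eta|<1}e^{i\eta\cdot y}\,\frac{i\,e^{i\kappa t}}{2\kappa}\,d^{n-1}\eta.
\]
Since $\theta(\kappa)=1$, the difference $h=G-U$ is the real function
\[
h(t,y)=(2\pi)^{1-n}\int_{|\eta|<1}e^{i\eta\cdot y}\int_{-\infty}^0\check\theta(t-t')\,\frac{\sin(\kappa t')}\kappa\,dt'\,d^{n-1}\eta .
\]
The inner integral and all its $t$-derivatives are bounded for $t>-3$ and decrease rapidly as $t\to+\infty$, uniformly in $\eta$. By Plancherel's theorem in $y$,
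\begin{equation}\label{4.10}
h\in H^{n+4}(\{t>-3\}).
\end{equation}
The block $E_{jl}$ corresponds to convolution with $h(x)$ if $j>l$, with $h(-x)$ if $j<l$, and with the mean of the two if $j=l$. In particular, $E$ is self-adjoint.

For $j\geq l$, multiply $h$ by a translate of a fixed cutoff which equals $1$ near $\ol{B(x^j-x^l,1)}$ and is supported in $B(x^j-x^l,2)$. This does not change the block. Write the product as a Fourier integral. By \eqref{4.4}, the kernel $e^{i\zeta\cdot x}$ gives a block of rank at most one and of norm at most $C(m_jm_l)^{1/2}(1+|\zeta|)^4$. Therefore
\[
\|E_{jl}\|_2^2\leq Cm_jm_l\,\|h\|^2_{H^{n+4}(B(x^j-x^l,2))},\quad j\geq l.
\]
For fixed $j$ these balls have bounded overlap, and by the ordering of the points they lie in $\{t>-3\}$. Summing over $l\leq j$ and then over $j$, and using \eqref{4.10}, one obtains $\|E\|_2^2\leq Cm$.
\end{proof}

\begin{corollary}\label{c4.4}
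Assume Hypothesis~\ref{h4.2}, and suppose that all $J_j$ take values in $H^{-1}_K$. Then
\begin{equation}\label{4.11}
\xi(1;K)\geq\Phi(I+\beta T)-C\beta^{3/2}m,\quad0<\beta\leq c.
\end{equation}
\end{corollary}

\begin{proof}
Let $M\geq1$. By \eqref{4.6} and \eqref{4.8}, $B_{b_M}$ has at most $CM^{-3/2}m$ eigenvalues larger than $M$. The operator $E$ has at most $CM^{-2}m$ such eigenvalues. Hence $B_b+E\leq C_1M$ as forms on a subspace of $\cX$ of codimension at most $CM^{-3/2}m$. By \eqref{2.3}, Lemma~\ref{l4.3}, and Lemma~\ref{l2.2}\,$(i)$,
\[
\xi(1;K)\geq\Phi(T+B_b+E)\geq\Phi(T+C_1MI)-CM^{-3/2}m .
\]
It remains to put $\beta=(C_1M)^{-1}$.
\end{proof}

The point of \eqref{4.11} is that the error is of higher order in $\beta$ than the gain in \eqref{3.5}. We can now prove the first main result.

\begin{theorem}\label{t4.5}
For each $n\geq2$ there are $\eps_n,c>0$ with the following property. If $K\subset\bbR^n$ is compact, $k>0$, and $\cQ$ is any translate of the standard grid of closed cubes of side $\eps_n/k$, then
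\begin{equation}\label{4.12}
\xi(k^2;K)\geq c\,k^n\sum_{Q\in\cQ}\pol(K\cap Q)\geq c\,k^n|K|.
\end{equation}
\end{theorem}

\begin{proof}
It is clear from \eqref{1.6} that $\pol(F)\geq|F|$ and $\pol(kF)=k^n\pol(F)$. So it suffices to prove the first inequality for $k=1$.

Apply Lemma~\ref{l4.1}\,$(ii)$ to each nonempty set $K\cap Q$. Sort the cubes into $n$ classes, according to which coordinate of $\nu$ equals $1$, and keep the class with the largest sum of the numbers $m$. After a permutation of the coordinates, $\nu_1=1$ for all cubes in this class. Their centers and the maps $J$ satisfy Hypothesis~\ref{h4.2}, and
\begin{equation}\label{4.13}
m=\sum_jm_j\geq\frac1n\sum_{Q\in\cQ}\pol(K\cap Q).
\end{equation}

We claim that $g_j\geq cm_j$ if $\eps=\eps_n$ is small enough. The quantity $g_j$ in \eqref{3.2} is homogeneous of degree two and locally Lipschitz in $(F_{+,j},F_{-,j})$ with respect to the Hilbert--Schmidt norm. It does not change if $F_{\pm,j}$ are followed by multiplication by $e^{i\omega\cdot\bar x}$. By \eqref{4.2}, therefore,
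\[
g_j\geq m_j\big(g-C\eps^{1/2}\big),
\]
where $g$ is the same quantity for the maps $F_\pm z=z_1-i(\nu\cdot\omega)z_2$, and $C$ does not depend on $\eps$. Let $\gamma>0$ be the mean of $\omega_1$ over $\Sigma_+$, and let $v=|\nu|^2/n\leq1$. As $\nu_1=1$,
\[
\Gamma_\pm:=F_\pm^*F_\pm=\alpha\begin{pmatrix}1&\mp i\gamma\\ \pm i\gamma&v\end{pmatrix}.
\]
The squares of the nonzero singular values of $F_-F_+^*$ are the nonzero eigenvalues of $\Gamma_+\Gamma_-$. Hence
\[
\|F_-F_+^*\|_1^2=\tr(\Gamma_+\Gamma_-)+2\det(\Gamma_+\Gamma_-)^{1/2}=\alpha^2\big((1+v)^2-4\gamma^2\big),
\]
and so
\[
g=\alpha\Big(1+v-\big((1+v)^2-4\gamma^2\big)^{1/2}\Big)\geq\alpha\gamma^2.
\]
This proves the claim and fixes $\eps_n$.

Since $a_j\leq C$, Theorem~\ref{t3.2}\,$(iii)$ and Corollary~\ref{c4.4} apply for small $\beta$. They give $\xi(1;K)\geq(c\beta-C\beta^{3/2})m$. Choosing $\beta$ small and using \eqref{4.13}, one obtains \eqref{4.12}.
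\end{proof}

If $K$ consists of many tiny grains, its capacity is much larger than the sum in \eqref{4.12}. The second main result covers this situation.

\begin{theorem}\label{t4.6}
Let $K\subset\bbR^n$ be compact and $k>0$. Then the following assertions hold: \\[1mm]
$(i)$ If $n\geq3$, then
\begin{equation}
\xi(k^2;K)\geq\frac{c\,\capa(kK)}{\ln^2(8+\capa(kK))}.
\end{equation}
$(ii)$ If $n\geq2$, then $\xi(k^2;K)\leq C\capa(kK)$.
\end{theorem}

\begin{proof}
We may take $k=1$. \\[2mm]
$(i)$ Apply Lemma~\ref{l4.1}\,$(i)$ to the intersections of $K$ with the cubes of a grid of side $\eps$. This gives data as in Hypothesis~\ref{h4.2}, with $\cX_j=\bbC$. Since capacity is subadditive, $m\geq\capa(K)$. Put
\[
e_x^\pm(\omega)=\mathbf 1_{\{|\omega_1|\geq\delta\}}e^{-i\omega\cdot x},\quad\omega\in\Sigma_\pm .
\]
By \eqref{4.1} we can fix $\eps$ and $\delta$, depending only on $n$, so that
\begin{equation}\label{4.15}
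a_j\geq\tfrac9{10}\alpha m_j,\quad
\big\|F_{\pm,j}-m_j^{1/2}e^\pm_{x^j}\big\|\leq\tfrac1{100}(\alpha m_j)^{1/2}.
\end{equation}

For a Hilbert--Schmidt operator $r:\sH_-\to\sH_+$, consider the function $\rho(x)=(e_x^+,re_x^-)$. It is the integral of the kernel $r(\omega,\omega')$ against $e^{i(\omega-\omega')\cdot x}$ over the set where $\omega_1\geq\delta$ and $\omega_1'\leq-\delta$. The image of the product measure on $S^{n-1}\times S^{n-1}$ under $\zeta=\omega-\omega'$ has the density $C|\zeta|^{-1}(4-|\zeta|^2)^{(n-3)/2}$ on $|\zeta|<2$. Since $n\geq3$, this density is bounded for $|\zeta|\geq2\delta$. The Cauchy--Schwarz inequality on the fibers and Plancherel's theorem give $\|\rho\|_{L^2}\leq C\|r\|_2$. As $\widehat\rho$ is supported in $|\zeta|\leq2$ and $\eps<1$, Parseval's identity yields
\begin{equation}\label{4.16}
\sum_j|\rho(x^j)|^2\leq\eps^{-n}\|\rho\|_{L^2}^2\leq C\|r\|_2^2 .
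\end{equation}

Let $\beta$ be small, and abbreviate $\Phi=\Phi(I+\beta T)$. Call the index $j$ {\it dark} if $|(e^+_{x^j},r_{j-1}e^-_{x^j})|\geq\alpha/2$, and let $D$ be the number of dark indices. The function $\psi(u)=u/\ln^2(8+u)$ is increasing on $[0,\infty)$. By \eqref{3.6}, \eqref{4.16}, and Lemma~\ref{l3.3},
\[
\psi(D)\leq C\Phi .
\]
If $j$ is not dark, then by \eqref{4.15} the $j$th term of the sum in \eqref{3.5} is at least $\alpha m_j/4$. All other terms are nonnegative, and $m_j\leq C$. Thus $m\leq C\beta^{-1}\Phi+CD$, and consequently
\[
\Phi\geq c\min\{\beta m,\psi(m)\}.
\]
Now take $\beta=\beta_0/\ln^2(8+m)$, so that $\beta m=\beta_0\psi(m)$. If $\beta_0$ is a sufficiently small constant, Corollary~\ref{c4.4} gives
\[
\xi(1;K)\geq\big(c-C\beta_0^{1/2}\big)\beta m\geq c'\psi(m)\geq c'\psi(\capa(K)).
\]
$(ii)$ Fix $\eps=\frac12n^{-1/2}$, and a smooth partition of unity $\{\phi_j\}$ which consists of the $\eps\bbZ^n$-translates of one function, with $\phi_j$ supported in $B_j=B(x^j,1/2)$. We keep only the balls which meet $K$. Let $\cY\subseteq H^{-1}_K$ be finite-dimensional. Let $\cX_j=\phi_j\cY\subset H^{-1}$, let $J_j$ be the inclusion, and let $m_j=\capa(K\cap\ol{B_j})$. Testing with $we^{-i\zeta\cdot x}$, where $w=1$ near $K\cap\ol{B_j}$, one verifies \eqref{4.4}. Multiplying a trial function for $\capa(K)$ by cutoffs shows that $m\leq C\capa(K)$.

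The map $\iota\tau=(\phi_j\tau)_j$ satisfies $J\iota\tau=\tau$. By duality and bounded overlap, $\|\iota\tau\|\leq C\|\tau\|_{H^{-1}}$. Let $f$ be the indicator function of $|\zeta|\leq4$. Then $b\geq(1+|\zeta|^2)^{-1}-f$, so that $B_b\geq3c_1-B_f$ as forms on $\iota\cY$, for some $c_1>0$. By \eqref{4.6} and Lemma~\ref{l4.3}, $B_f$ and $E$ have at most $Cm$ eigenvalues of modulus larger than $c_1$. Hence $B_b+E\geq c_1$ on a subspace of codimension at most $Cm$ in $\iota\cY$. Lemma~\ref{l2.2}\,$(i)$ and Theorem~\ref{t3.2}\,$(ii)$ now give
\[
\Phi(\cS_1\upharpoonright\cY)\leq\Phi(T+c_1I)+Cm\leq C\capa(K).
\]
By \eqref{2.3} this proves $(ii)$.
\end{proof}

Example \eqref{1.4} shows that assertion $(i)$ is false for $n=1$. We make no claim about it for $n=2$, where the proof of \eqref{4.16} breaks down.

\section{Interfaces and Tiling Domains} \label{s5}

In this section we apply the results of Section~\ref{s4}, first to regular sets and then to the walls of a tiling.

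\begin{corollary}\label{c5.1}
Let $n\geq2$ and $n-2<s\leq n$. Suppose that the compact set $K\subset\bbR^n$ satisfies
\[
C_0^{-1}r^s\leq\cH^s(K\cap B(x,r))\leq C_0r^s,\quad x\in K,\ 0<r\leq\diam(K).
\]
Then, with constants which depend only on $n$, $s$, and $C_0$,
\begin{equation}\label{5.1}
c\,k^s\cH^s(K)\leq\xi(k^2;K)\leq Ck^s\cH^s(K),\quad k\diam(K)\geq1.
\end{equation}
\end{corollary}

\begin{proof}
Let $k=1$. At most $C\cH^s(K)$ cubes of $\cQ$ meet $K$, so the upper bound follows from Theorem~\ref{t4.6}\,$(ii)$. It also follows that at least $c\,\cH^s(K)$ cubes $Q$ satisfy $\cH^s(K\cap Q)\geq c$. For such a cube, let $\mu$ be the restriction of $\cH^s$ to $K\cap Q$. Then $\mu(B(x,r))\leq Cr^s$ for all $x$ and $r$. Since $s>n-2$, the trace inequality (see \cite[Sect.~1.4]{Ma11}) and Poincar\'e's inequality give
\[
\inf_{a\in\bbC}\int|w-a|^2\,d\mu\leq C\|\nabla w\|_{L^2}^2,\quad w\in C_0^\infty(\bbR^n).
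\]
Hence $\inf_{a\in\bbR^n}\int|x-a|^2\,d\mu\leq C\pol(K\cap Q)$. The left-hand side is at least $c$, because a sufficiently small ball carries at most half of the mass of $\mu$. Now apply Theorem~\ref{t4.5}.
\end{proof}

In particular, \eqref{5.1} holds with $s=n-1$ for the Dirichlet decoupling along the boundary $\cC$ of a bounded Lipschitz domain.

No regularity is available for the walls of a general tiling. The following lemma replaces it.

\begin{lemma}\label{l5.2}
Let $n\geq2$, let $K\subset\bbR^n$ be closed, and let $Q$ be a closed cube with sides parallel to the axes. If $|U\cap Q|\leq\frac34|Q|$ for every connected component $U$ of $\bbR^n\backslash K$, then $\pol(K\cap Q)\geq c|Q|$.
\end{lemma}

\begin{proof}
By scaling, let $Q$ be the unit cube. Suppose that there is a sequence of such sets $K$ with $\pol(K\cap Q)\to0$. We suppress the index and pass to subsequences freely. Since $|K\cap Q|\to0$, there are unions $O$ of components of $\bbR^n\backslash K$ with $\frac14\leq|O\cap Q|\leq\frac34$.

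For $i=1,2$, definition \eqref{1.6} provides smooth functions $u_i$ which vanish near $K\cap Q$ and satisfy $\|\nabla(u_i-x_i)\|_{L^2}\to0$. By Poincar\'e's inequality, $\widetilde u_i=u_i/\|u_i\|_{H^1(Q)}$ converges in $H^1(Q)$ and a.e.\ to a nonzero affine function $\ell_i$ of $x_i$ alone. As $\partial O\subseteq K$, the functions $\widetilde u_i\mathbf 1_O$ are bounded in $H^1(Q)$. So they converge weakly in $H^1(Q)$ and a.e. It follows that $\mathbf 1_O$ converges a.e.\ in $Q$ to an indicator function $\chi$, and that $\ell_i\chi\in H^1(Q)$ for $i=1,2$.

Thus $\chi$ is locally in $H^1$, and hence locally constant, in the interior of $Q$ outside the set $\{\ell_1=\ell_2=0\}$. This set is empty or is an affine subspace of codimension two, so it does not disconnect the cube. Therefore $\chi$ is constant, which contradicts $\frac14\leq\int_Q\chi\,d^nx\leq\frac34$.
\end{proof}

We say that a nonempty bounded open set $\Omega$ {\it tiles} $\bbR^n$ if there are pairwise disjoint isometric copies $\Omega_i$ of $\Omega$ whose union has a complement of measure zero. Neither periodicity of the tiling nor regularity of $\partial\Omega$ is assumed.

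\begin{theorem}\label{t5.3}
For each $n\geq2$ there is $c>0$ such that every $\Omega$ which tiles $\bbR^n$ satisfies
\begin{equation}\label{5.2}
N(\lambda;\Omega)\leq W(\lambda;\Omega)-c\min\big\{W(\lambda;\Omega),\,W(\lambda;\Omega)^{1-1/n}\big\},\quad\lambda>0.
\end{equation}
In particular, \eqref{1.9} holds.
\end{theorem}

\begin{proof}
For $R\in\bbN$, let $B_R$ be the open ball of radius $R$ about the origin, let $I_R$ be the set of indices with $\Omega_i\subseteq B_R$, and put
\[
K_R:=\ol{B_R}\,\big\backslash\bigcup_{i\in I_R}\Omega_i .
\]
Since $\Omega$ is bounded, $\#I_R\,|\Omega|/|B_R|\to1$ as $R\to\infty$. The operator $A_{K_R}$ is the orthogonal sum of $A_{\ol{B_R}}$ and of $\#I_R$ copies of $-\Delta_{D,\Omega}$. So \eqref{1.1} gives
\begin{equation}\label{5.3}
\xi(\lambda;K_R)=\xi\big(\lambda;\ol{B_R}\big)-\#I_R\,N(\lambda;\Omega)\,\text{ for a.e.\ }\lambda>0.
\end{equation}
Moreover, $\xi(\lambda;\ol{B_R})=\xi(\lambda R^2;\ol{B_1})$ is monotone in the radius. The Weyl law \eqref{1.3} for the ball (\cite{JK78}, \cite{Ro96}) therefore yields
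\begin{equation}\label{5.4}
\xi\big(\lambda;\ol{B_R}\big)=(1+o(1))W(\lambda;B_R),\quad R\to\infty.
\end{equation}
We will show that for every $k>0$,
\begin{equation}\label{5.5}
\liminf_{R\to\infty}\frac{\xi(k^2;K_R)}{|B_R|}\geq c\,k^n\min\big\{1,(k^n|\Omega|)^{-1/n}\big\}.
\end{equation}
Then \eqref{5.3}--\eqref{5.5} give \eqref{5.2} for a.e.\ $\lambda$, and hence for all $\lambda$, as $N(\,\cdot\,;\Omega)$ is right-continuous. At $\lambda=\lambda_j(\Omega)$ one first gets $W\geq j\geq1$, and then $W\geq j+cj^{1-1/n}$, which is \eqref{1.9}.

To prove \eqref{5.5} we may assume $k=1$, allowing $R$ to be real. Let $\eps=\eps_n$ and $Q_z=z+[0,\eps]^n$. Let $\mathcal G$ be the set of $z\in\bbR^n$ for which $K_R$ and $Q_z$ satisfy the assumption of Lemma~\ref{l5.2}. By averaging, some translate of $\eps\bbZ^n$ contains at least $\eps^{-n}|\mathcal G|$ points of $\mathcal G$. Theorem~\ref{t4.5} and Lemma~\ref{l5.2} thus imply
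\begin{equation}\label{5.6}
\xi(1;K_R)\geq c|\mathcal G|.
\end{equation}

For $i\in I_R$ put $f_i(z)=\eps^{-n}|\Omega_i\cap Q_z|$ and $D_i=\{f_i>3/4\}$. Since $\int f_i\,d^nz=|\Omega|$, one has $|D_i|\leq\frac43|\Omega|$. If $Q_z\subset B_R$ and $z$ lies in no $D_i$, then $z\in\mathcal G$. Hence
\begin{equation}\label{5.7}
|\mathcal G|+\sum_{i\in I_R}|D_i|\geq(1-o(1))|B_R|.
\end{equation}
Next, $f_i$ is Lipschitz with constant $n^{1/2}/\eps$. Let $D_i^+$ be the open neighborhood of $D_i$ of radius $\eps/(4n^{1/2})$. Then $f_i>1/2$ on $D_i^+$. So the sets $D_i^+$ are pairwise disjoint, and $D_i^+\backslash D_i\subseteq\mathcal G$. By the Brunn--Minkowski inequality,
\begin{equation}\label{5.8}
|\mathcal G|\geq\sum_{i\in I_R}|D_i^+\backslash D_i|\geq c\sum_{i\in I_R}|D_i|^{1-1/n}\geq c|\Omega|^{-1/n}\sum_{i\in I_R}|D_i|.
\end{equation}
Combining \eqref{5.7} and \eqref{5.8} gives $(1+C|\Omega|^{1/n})|\mathcal G|\geq(1-o(1))|B_R|$. With \eqref{5.6}, this proves \eqref{5.5}.
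\end{proof}

\begin{remark}\label{r5.4}
$(i)$ For a cube, counting lattice points gives $N\geq W-CW^{1-1/n}$, so the remainder in \eqref{5.2} has the optimal order. For $n=1$ no remainder is possible, since $N=W$ at every eigenvalue of an interval. \\[1mm]
$(ii)$ Let $\Omega$ be any bounded open set, and form $K_R$ from a periodic packing of copies of $\Omega$. Then \eqref{5.3} and \eqref{5.4} remain valid. They show that the inequality $\xi(\lambda;K)\geq W(\lambda;K)$, if true for all compact $K$, would imply P\'olya's conjecture for $\Omega$. Theorem~\ref{t4.5} gives this inequality only up to a factor which depends on $n$.
\end{remark}

\end{document}
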